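\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{color}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\defn}[1]{\textcolor{blue}{\emph{#1}}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CD}{\mathcal D}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Unlabeled Distance Geometry is Hard in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take $n$ points in $\RR^d$ and list all of their pairwise distances, without
recording which pair produced which distance. For generic points, the list
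determines the points up to congruence, and they can be recovered in polynomial
time. We study the same problem for arbitrary points, with $d$ held fixed.

We show that it is intractable. For every $d\ge 6$, recovery is NP-hard under
randomized Turing reductions. For every $d\ge 3$, recovery is hard on average,
provided that one-way functions exist. In both results the data are complete
and exact, and the squared distances are integers of size polynomial in $n$.
The difficulty comes from the missing labels alone.
\end{abstract}

\section{Introduction}

Throughout, the dimension $d$ is a constant.

\begin{definition}
The \defn{distance list} $D(X)$ of a set $X$ of $n$ points in $\RR^d$ is the
multiset of its $\binom n2$ squared interpoint distances. A
\defn{realization} of a multiset $\CD$ of positive integers is a set
$X\subset\RR^d$ with $D(X)=\CD$. The \defn{reconstruction problem} in $\RR^d$
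asks for a realization of a given $\CD$, if there is one.
\end{definition}

A realization need not have rational coordinates, so an algorithm reports it
by its matrix of squared distances. In other words, the algorithm only has to
put the labels back. A proposed labeling can be checked by linear algebra on
the Gram matrix, and so the existence of a realization is a problem in NP. We
are interested in the following question:
\begin{center}
\textit{Can a point set be recovered efficiently from the complete and exact
list of its distances?}
\end{center}

For generic points the situation is well understood. Boutin and
Kemper~\cite{BK} showed that $D(X)$ determines a generic $X$ up to congruence.
Gortler, Theran and Thurston~\cite{GTT} proved that, for $d\ge2$ and known
$n$, the unlabeled edge lengths of any generically globally rigid graph
already suffice; see~\cite{GGJ} for a strengthening. From a complete list, a
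generic $X$ can be rebuilt in polynomial time by
trilateration~\cite{dux,tri}. Further algorithms for generic or random points
appear in~\cite{CGT,ES}. All of these results rely on the absence of
accidental relations among the distances.

The theorem of~\cite{GTT} comes with no algorithm, and its authors point to
Saxe's NP-hardness theorem~\cite{saxe} as an obstacle. But Saxe's instances
are hard because distances are missing. With all distances present and
labeled, recovery is easy. What is lost when we remove only the labels is a
separate matter.

This problem was studied systematically by Skiena, Smith and
Lemke~\cite{SSL,LSS}. For $d=3$ it is the idealized form of determining a
nanostructure from its pair distribution function~\cite{juhas,dux}, where
repeated distances are the norm. On the line, polynomial factorization solves
it in time polynomial in $n$ and the largest distance~\cite{LW,LSS}. Several
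variants are known to be NP-hard~\cite{LSS}, including those with erroneous,
missing or extra distances~\cite{CE,CEP}. We know of no earlier hardness
result for complete and exact lists in a fixed dimension. The obstacle is easy
to see. A reduction has to write down every distance of a configuration that
it does not know, so almost all of these distances must be independent of the
hidden solution.

In this paper we prove two such results.

\begin{theorem}\label{thm:np}
Let $d\ge 6$. The reconstruction problem in $\RR^d$ is NP-hard under
randomized Turing reductions. More precisely, given an oracle for this
problem, circuit satisfiability can be decided without error in expected
polynomial time. Every query is a list of integers bounded by a polynomial in
the number of points.
\end{theorem}

In the dimension of physical interest, we obtain hardness from the weakest
standard assumption of cryptography.

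\begin{theorem}\label{thm:owf}
Let $d\ge3$, and suppose that one-way functions exist. Then there is a
polynomial-time samplable family of distributions on finite sets
$X\subset\ZZ^d$, with coordinates bounded by a polynomial in $|X|$, such that
no randomized polynomial-time algorithm finds a realization of $D(X)$ with
non-negligible probability.
\end{theorem}

\begin{remark}
Any realization counts as a success in Theorem~\ref{thm:owf}, not only $X$
itself. An efficient reconstruction algorithm in $\RR^3$ would therefore
invert every efficiently computable function on average. For instance, it
would factor products of two random primes.
\end{remark}

\begin{remark}
Since our numbers are polynomially bounded, both theorems rule out
pseudo-polynomial algorithms, in contrast with the line. We do not settle the
case $d=2$, and we do not prove NP-hardness for $d=3,4,5$. See
Section~\ref{sec:issues}.
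\end{remark}

The proofs hide information in reflections. Each point is confined to one of
two positions that are mirror images of each other, so that a realization is a
choice of signs (Section~\ref{sec:signs}). A three-dimensional grid of side
$N$ has $N^3$ points but only $O(N^2)$ distinct distances. Thus the distances
within the grid reveal a vanishing fraction of the signs, while a few distant
points can impose linear equations on all of them. This lets a reconstruction
oracle find collisions for any compressing function, which gives
Theorem~\ref{thm:owf} (Section~\ref{sec:three}). To prove
Theorem~\ref{thm:np}, we first use this ability to build gadgets that can be
flipped independently without changing any distance count. We then use the
gadgets as Boolean variables (Section~\ref{sec:six}).

Some of the ingredients are familiar from elsewhere. Inverting a compressing
function to find collisions is a standard step in cryptography (see,
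e.g.,~\cite{ajtai}), as is the observation that this survives bounded
leakage~\cite{ADW,KV}. Our gadgets exist by the pigeonhole argument of
Siegel's lemma. We choose them one at a time, each orthogonal to the earlier
ones, as in the classical diagonalization of systems of forms~\cite{birch}.
Generating functions have long been used to study sets with equal distance
lists~\cite{RS}.

\section{Background}

Here we fix notation and collect the outside results that we use.

\subsection{Patterns}

Let $\sigma$ and $\tau$ be the reflections of $\RR^d$ that negate the first
and the second coordinate, respectively. The \defn{mirror} is the hyperplane
fixed by $\sigma$.

\begin{definition}
For finitely supported functions $f,g:\ZZ^d\to\ZZ$, we define the
\defn{distance pairing}
\[
\pr fg:=\sum_{x,y}f(x)g(y)\,q^{|x-y|^2}\in\ZZ[q].
\]
We say that $f$ and $g$ are \defn{orthogonal} if $\pr fg=0$.

A \defn{pattern} is a finitely supported function $u:\ZZ^d\to\{0,\pm1\}$ with
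$u(\sigma x)=-u(x)$. Its point set is $X(u):=\{x: u(x)=1\}$.
\end{definition}

The pairing is symmetric, bilinear and invariant under isometries. In
particular, a function that is odd under $\sigma$ is orthogonal to one that is
even. The indicator function of $X(u)$ is $(|u|+u)/2$, and so
\begin{equation}\label{eq:energy}
4\sum_{x,y\in X(u)}q^{|x-y|^2}=\pr{|u|}{|u|}+\pr uu .
\end{equation}
Hence, among patterns with a given support, $D(X(u))$ and $\pr uu$ determine
each other.

We also write a pattern $u$ as the Laurent polynomial $U=\sum_x u(x)z^x$ in
$z_1,\dots,z_d$, and we write $U^\tau$ for the result of replacing $z_2$ by
$z_2^{-1}$.

\subsection{Circuits}

We use Boolean circuits built from the constant $1$ and from AND and XOR gates
with two distinct inputs. Such a circuit is easily turned into linear
equations.

\begin{lemma}\label{lem:circuit}
From a circuit $h$ we can compute in polynomial time a matrix $A$, with
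entries in $\{0,\pm1\}$ and between one and five non-zero entries in each row,
with the following property. There are efficiently computable injections
$\xi\mapsto s(\xi)\in\{\pm1\}^K$ and $\gamma\mapsto\beta(\gamma)$ such that the
solutions $s\in\{\pm1\}^K$ of $As=\beta(\gamma)$ are exactly the vectors
$s(\xi)$ with $h(\xi)=\gamma$. The vector $s(\xi)$ contains the bits of $\xi$,
written as signs.
\end{lemma}

\begin{proof}
For a gate with input bits $a,b$, introduce three bits $e,c,c'$ and the
equations $a+b-e-c-c'=0$ and $c-c'=0$. These force $e$ to be the XOR and
$c=c'$ to be the AND of the inputs. Add one equation for the constant wire and
one for each output wire. Finally, change from $\{0,1\}$ to $\{\pm1\}$ by an
affine substitution.
\end{proof}

The next statement follows from the existence of universal one-way hash
functions, which were introduced by Naor and Yung and built from arbitrary
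one-way functions by Rompel.

\begin{theorem}[\cite{NY,rompel}]\label{thm:rompel}
Suppose that one-way functions exist. Then there is a polynomial-time
samplable family of circuits $h:\{0,1\}^k\to\{0,1\}^{k-1}$ with the following
property. No randomized polynomial-time algorithm, given $h$ and a uniformly
random $\xi$, finds $\xi'\ne\xi$ with $h(\xi')=h(\xi)$ with non-negligible
probability.
\end{theorem}

\subsection{Two arithmetic facts}

Given $K$, we always put $P_j:=j+2Kj^2$ for $1\le j\le K$.

\begin{lemma}\label{lem:sidon}
The differences $P_l-P_j$, over ordered pairs with $l\neq j$, are distinct and
non-zero.
\end{lemma}

\begin{proof}
The difference modulo $2K$ determines $l-j$. The difference itself then
determines $l^2-j^2$, and hence $l+j$.
\end{proof}

We will also need a weak form of the theorems of Gauss and Siegel on sums of
three squares.

\begin{theorem}[see \cite{gross}]\label{thm:three}
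There is a constant $c>0$ such that every positive integer $n\equiv1\pmod4$
equals $|y|^2$ for at least $cn^{1/3}$ vectors $y\in\ZZ^3$.
\end{theorem}

By symmetry, at least a sixth of these vectors have a positive second
coordinate.

\section{From Lists to Signs}\label{sec:signs}

In this section we reduce an algebraic problem about patterns to the
reconstruction problem. After that, we will not need to consider general point
sets again.

Let $d\ge3$ and let $R$ be a positive integer. Put $\lambda:=10dR^2$ and
$t:=(\lambda,\lambda^2,\dots,\lambda^d)$.

\begin{definition}
A \defn{mask} is a Laurent polynomial $a=\sum_v a_vz^v$ that does not involve
$z_1$, and has coefficients in $\{0,\pm1\}$ and exponents in $[-R,R]$. The
\defn{far pattern} of two masks $a,b$ is the pattern $\alpha=\alpha(a,b)$ with
\[
\alpha(t-v)=a_v,\qquad \alpha(\tau(t-v))=b_v,
\]
which vanishes away from these points and their mirror images.

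A \defn{sign system} of size $R$ prescribes the support of a pattern $u$ in
$[-R,R]^d$, the supports of two non-zero masks $a$ and $b$, a Laurent
polynomial $F$, and a polynomial $E(q)$. A \defn{solution} is a triple
$(u,a,b)$ with these supports such that
\begin{equation}\label{eq:system}
aU+bU^\tau=F,\qquad \pr uu+\pr\alpha\alpha=E .
\end{equation}
We identify the solutions $(u,a,b)$ and $(-u,-a,-b)$.
\end{definition}

\begin{proposition}\label{prop:signs}
From a sign system of size $R$ we can compute, in polynomial time, a list
$\CD$ of integers of size $R^{O(1)}$ whose realizations in $\RR^d$, up to
congruence, are in bijection with the solutions of the system. The bijection
is computable in polynomial time in both directions, and it sends each
solution to a subset of $\ZZ^d$ with coordinates of size $R^{O(1)}$.
\end{proposition}

The main step is to confine every point to two possible positions. We do this
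with $d+1$ extra points on the mirror, placed at rapidly increasing distances.
Such points cannot see any signs.

\begin{lemma}\label{lem:frame}
Let $S\subset\ZZ^d\cap[-R,R]^d$ be invariant under $\sigma$ and disjoint from
the mirror, with $|S|\ge4$. Let $E\in\ZZ[q]$. We can compute in polynomial time
a set $\Phi$ of $d+1$ integer points on the mirror, and a list $\CD$, with the
following property. Up to congruence, the realizations of $\CD$ are exactly
the sets $X(u)\cup\Phi$, where $u$ is a pattern with support $S$ and
$\pr uu=E$. The realization determines $\pm u$, which can be computed from it
in polynomial time. All of the numbers involved have size $R^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\nu:=|S|/2$ and $\Delta:=2\sqrt d\,R$. By~\eqref{eq:energy}, $S$ and $E$
prescribe the distance list of $X(u)$. Unless this is a list of $\binom\nu2$
positive integers that are at most $\Delta^2$, there is no such $u$, and we
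output the unrealizable list $\{1,1,9\}$. Otherwise we call it the
\emph{inner list}.

Let $M:=5R$ and $\Lambda:=CR^{d+1}$, where $C$ is a sufficiently large integer
depending on $d$. Define
\[
w_1:=e_2,\qquad w_i:=e_2+e_{i+1}\quad(2\le i<d),\qquad
w_d:=\sum_{i<d}M^iw_i .
\]
The vectors $w_1,\dots,w_{d-1}$ span the mirror. The set $\Phi$ consists of
\[
f_0:=\Lambda e_2,\qquad f_i:=f_0+L_iw_i\quad(1\le i\le d),\qquad
\text{where } L_i:=\Lambda^{2i+1}.
\]
For $0\le i\le d$, let \emph{row $i$} be the list of squared distances from
$f_i$ to $f_0,\dots,f_{i-1}$ and to one point from each mirror pair in $S$.
This does not depend on which points are chosen. Let $\CD$ be the union of the
inner list and the rows. Every set $X(u)\cup\Phi$ as in the statement realizes
$\CD$.

Conversely, let $Y$ be a realization. We proceed in three steps.

\emph{The far points.} The $\nu+d$ distances in row $d$ exceed $|f_d|/2$, and
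all other distances are less than $|f_d|/8$. So being closer than $|f_d|/4$ is
an equivalence relation on $Y$, and exactly $|Y|-1$ pairs are inequivalent.
This is possible only if there are two classes, one of which is a single
point. Call that point $y_d$. Removing it and repeating the argument, we find
points $y_d,\dots,y_0$ and a set $Y_0$ of $\nu$ remaining points. The set
$Y_0$ realizes the inner list, and row $i$ consists of the squared distances
from $y_i$ to $Y_0\cup\{y_0,\dots,y_{i-1}\}$.

\emph{Their mutual distances.} Row $i$ contains $\nu$ distances within
$\Delta/2$ of $|f_i|$, and the $i$ distances $|f_i-f_j|=|f_i|-c_{ij}$, for
$j<i$. The cosine of the angle between $f_i$ and $f_j$ is at least $1/d$, and
$|f_{j+1}|\ge\Lambda|f_j|$. Hence
\[
|f_j|/(2d)\le c_{ij}\le|f_j| .
\]
Each of the latter $i$ distances therefore differs by more than $\Delta$ from
every other distance in the row. Since $Y_0$ has at least two points and
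diameter at most $\Delta$, it receives the first $\nu$ distances. Applying
this to rows $i$ and $j$, the triangle inequality gives
$|y_i-y_j|\ge|f_i|-|f_j|-\Delta$. This exceeds $|f_i|-c_{ij'}$ for all $j'>j$.
By induction on $j$, we get $|y_i-y_j|=|f_i-f_j|$. After a congruence, we may
assume that $y_i=f_i$ for all $i$.

\emph{The remaining points.} Let $x\in Y_0$. For each $i$ there is a point
$x^{(i)}\in S$ with $|x-f_i|=|x^{(i)}-f_i|$. For $i\ge1$, the number
\[
\delta_i:=|x-f_0|^2-|x^{(i)}-f_0|^2=|x^{(0)}-f_0|^2-|x^{(i)}-f_0|^2
\]
is an integer with $|\delta_i|\le4dR\Lambda$. Expanding
$|x-f_i|^2=|x^{(i)}-f_i|^2$, we find
\begin{equation}\label{eq:coord}
w_i\cdot x=w_i\cdot x^{(i)}+\frac{\delta_i}{2L_i}.
\end{equation}
The definition of $w_d$ now gives
\[
\sum_{i<d}M^i\,w_i\cdot\bigl(x^{(i)}-x^{(d)}\bigr)
=\frac{\delta_d}{2L_d}-\sum_{i<d}\frac{M^i\delta_i}{2L_i}.
\]
The left side is an integer and the right side has absolute value less than
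$1$, so both vanish. On the right, the first non-zero term would outweigh all
later ones, so every $\delta_i$ is zero. On the left, the integers
$w_i\cdot(x^{(i)}-x^{(d)})$ have absolute value at most $4R<M$, so they are
zero too. By~\eqref{eq:coord}, $x$ and $x^{(d)}$ have the same projection to
the mirror. Since $\delta_d=0$, they are equally far from $f_0$. Thus $x$ is
$x^{(d)}$ or $\sigma x^{(d)}$.

The same argument, applied to $x\in S$, shows that different mirror pairs in
$S$ have different distances from $f_d$. Row $d$ then tells us that $Y_0$
contains exactly one point of each pair. So $Y_0=X(u)$ for a pattern $u$ with
support $S$, and $\pr uu=E$ by~\eqref{eq:energy}.

Finally, the distance matrix of $Y$ identifies each $y_i$, and identifies the
mirror pair of each point of $Y_0$. Since $|x-x'|\ne|x-\sigma x'|$ for
$x,x'\in S$, it determines all relative signs, and so $\pm u$. The patterns
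$u$ and $-u$ give congruent sets.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:signs}]
Let $u,a,b$ have the prescribed supports, and write
$aU+bU^\tau=\sum_wF'_wz^w$. Since $u$ and $\alpha$ are both odd under
$\sigma$,
\[
\pr u\alpha=2\sum_{v,x}\bigl(a_vu(x)+b_vu(\tau x)\bigr)q^{|t-v-x|^2}
=2\sum_wF'_w\,q^{|t-w|^2}.
\]
Here $w$ ranges over $[-2R,2R]^d$. For distinct $w,w'$ in this range we have
$|2t\cdot(w-w')|\ge\lambda>4dR^2$, so the exponents $|t-w|^2$ are distinct.
They are all at least $\lambda^6/2$, because $d\ge3$. On the other hand,
$\pr uu$ and $\pr\alpha\alpha$ have degree less than $\lambda^6/2$.

If $E$ has larger degree than this, or $F$ has an exponent outside
$[-2R,2R]^d$, there is no solution. Otherwise~\eqref{eq:system} is equivalent
to the single equation
\[
\pr{u+\alpha}{u+\alpha}=E+4\sum_wF_w\,q^{|t-w|^2}.
\]
Now apply Lemma~\ref{lem:frame} to the support of $u+\alpha$, with $2\lambda^d$
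in place of $R$.
\end{proof}

\section{$d=3$}\label{sec:three}

In this section we prove the following proposition, and deduce
Theorem~\ref{thm:owf} from it. The construction uses only the first three
coordinates, so it applies to every $d\ge3$.

\begin{proposition}\label{prop:collide}
Let $d\ge3$. There is a randomized polynomial-time procedure with the
following behavior. Its input is a circuit $h:\{0,1\}^k\to\{0,1\}^{k-1}$ and a
uniformly random $\xi\in\{0,1\}^k$. It builds a set $X\subset\ZZ^d$, with
$|X|\ge k$ and coordinates polynomial in $|X|$, and passes $D(X)$ to a solver.
If the solver returns a realization with probability $\varepsilon$, then the
procedure outputs $\xi'\neq\xi$ with $h(\xi')=h(\xi)$ with probability at
least $(\varepsilon-2^{-k-10})/10$.
\end{proposition}

The idea is to store a separate input to $h$ at each site of a large grid. The
distance list will fix the value of $h$ at every site, but will say very
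little else.

\begin{lemma}\label{lem:grid}
Let $A$ be a non-zero $m\times K$ matrix with entries in $\{0,\pm1\}$. There
is an integer $N\ge K+100$, polynomial in $mK$, such that the following holds
for the grid $\Gamma:=\{1,\dots,N\}^3$. From any map $s:\Gamma\to\{\pm1\}^K$ we
can compute in polynomial time a sign system of size polynomial in $N$,
together with a solution, such that:
\begin{enumerate}
\item[(a)] the system is determined by $A$, the vectors $As(x)$ for
$x\in\Gamma$, and a string of at most $N^3/10$ further bits;
\item[(b)] from any solution we can compute a map $s':\Gamma\to\{\pm1\}^K$
with $As'(x)=As(x)$ for all $x\in\Gamma$.
\end{enumerate}
\end{lemma}

A far point sees every sign, and so a mask that reads the sums we want will
also read many terms that we do not. We cancel those terms against copies that
have the opposite parity under $\tau$.

\begin{proof}
For $1\le j\le K$, let
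\[
V_j:=\sum_{x\in\Gamma}s_j(x)\,(z_1^{x_1}-z_1^{-x_1})(z_2^{x_2}+z_2^{-x_2})\,
z_3^{x_3}.
\]
Put $\eta:=z_2^{3N}$, $\zeta:=z_3^N$ and $T:=3P_K$. By \emph{column $e$} of a
Laurent polynomial we mean its terms with $z_2$-exponent in $3Ne+[-N,N]$. By
\emph{block $e$} we mean its terms with $z_3$-exponent in $Ne+[1,N]$. Define
\[
V:=\sum_l\zeta^{P_l}V_l,\qquad c:=\sum_{r,j}A_{rj}\,\zeta^{rT-P_j}.
\]
Then $cV=G+W$, where
\[
G:=\sum_r\zeta^{rT}\sum_jA_{rj}V_j,\qquad
W:=\sum_r\sum_{j\ne l}A_{rj}\,\zeta^{rT+P_l-P_j}V_l .
\]
By Lemma~\ref{lem:sidon}, the summands of $W$ lie in distinct blocks, and none
of them lies in a block $rT$. So $W$ is a pattern whose support does not
depend on $s$. Both $V$ and $W$ are even under $\tau$. With the reference term
$\rho:=\eta^5(z_1-z_1^{-1})$, we set
\[
U:=V-(\eta-\eta^{-1})W+\rho,\qquad
a:=(\eta-\eta^{-1})c+1,\qquad b:=(\eta-\eta^{-1})c-1 .
\]
These are a pattern and two masks, with exponents bounded by some
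$R=O(mK^3N)$. Our sign system has their supports, and has $E$ and $F$ chosen so
that $(u,a,b)$ is a solution.

If $Z=Z_e+Z_o$ is the splitting of a Laurent polynomial into its even and odd
parts under $\tau$, then
\begin{equation}\label{eq:parity}
aZ+bZ^\tau=2(\eta-\eta^{-1})\,c\,Z_e+2Z_o .
\end{equation}
Taking $Z=U-\rho$, we see that
\[
F=2(\eta-\eta^{-1})G+a\rho+b\rho^\tau .
\]
This depends on $s$ only through the vectors $As(x)$. The polynomial $E$
depends on $s$ only through $\pr uu$, which has $O(R^2)$ coefficients, each of
size $O(R^6)$. It can thus be written with $O(m^2K^6N^2\log N)$ bits. This is
at most $N^3/10$ when $N$ is a large enough constant multiple of $(mK)^7$,
which proves (a).

For (b), let $(u',a',b')$ be any solution. After a global change of sign,
$U'=Z+\rho$, where $Z$ lies in columns $-1,0,1$. Then $a'Z+b'Z^\tau$ lies in
columns $-2,\dots,2$. The term $a'\rho$ lies in columns $4,5,6$, and
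$b'\rho^\tau$ lies in columns $-6,-5,-4$. Comparing with $F$, we get $a'=a$
and $b'=b$. By~\eqref{eq:parity},
\[
(\eta-\eta^{-1})\,c\,Z_e+Z_o=(\eta-\eta^{-1})G .
\]
We read this equation one column at a time. Since $c\ne0$, column $2$ says
that $Z_e$ vanishes in column $1$, and hence also in column $-1$. Column $0$
then says that $Z_o$ vanishes in column $0$. So $Z_e$ is column $0$ of $Z$,
and it has the form $\sum_l\zeta^{P_l}V'_l$, where the $V'_l$ come from some
map $s':\Gamma\to\{\pm1\}^K$. Finally, column $1$ says that $cZ_e-G$ has the
same support as $W$. It therefore vanishes in every block $rT$. This means
that $\sum_jA_{rj}V'_j=\sum_jA_{rj}V_j$ for each $r$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:collide}]
Let $A$ be the matrix that Lemma~\ref{lem:circuit} gives for $h$. Choose a
uniformly random site $x^*\in\Gamma$ and put $\xi(x^*):=\xi$. At all other
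sites, choose $\xi(x)\in\{0,1\}^k$ independently and uniformly. Apply
Lemma~\ref{lem:grid} to the map $x\mapsto s(\xi(x))$, and let $X$ be the set
that Proposition~\ref{prop:signs} assigns to the resulting solution.

If the solver returns a realization of $D(X)$, then part (b) and
Lemma~\ref{lem:circuit} give strings $\xi'(x)$ with $h(\xi'(x))=h(\xi(x))$ at
all sites. We output $\xi'(x^*)$. For the analysis, we set every $\xi'(x)$ to
zero when the solver fails.

Let $n_0:=N^3$, and fix the random choices of the solver. By part (a), the map
$\xi'$ is a function of the values $h(\xi(x))$ and of a string $\omega$ of at
most $n_0/10$ bits. Fix a value for $\omega$, and consider the guesses
$\xi'(x)$ computed from this value. Given all of the $h(\xi(x))$, the strings
$\xi(x)$ are independent and uniform in their fibers. The expected reciprocal
size of the fiber containing a uniform string is at most $2^{k-1}/2^k=1/2$.
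So, for any $I\subseteq\Gamma$, the guesses are correct at all sites of $I$
with probability at most $2^{-|I|}$.

There are at most $2^{0.47n_0}$ sets $I$ with $|I|\ge0.9n_0$. By a union bound
over $\omega$ and $I$, the probability that $\xi'$ agrees with $\xi$ at
$0.9n_0$ or more sites is at most
\[
2^{(0.1+0.47-0.9)n_0}\le2^{-k-10}.
\]
Hence, with probability at least $\varepsilon-2^{-k-10}$, the solver succeeds
and $\xi'(x)\ne\xi(x)$ at more than a tenth of the sites. Since $\xi$ is
uniform, $x^*$ is independent of the map $x\mapsto\xi(x)$, and so of the
solver's answer. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:owf}]
Draw $h$ from the family in Theorem~\ref{thm:rompel}, draw $\xi$ uniformly,
and let $X$ be the set built in Proposition~\ref{prop:collide}. A solver with
non-negligible success probability on $D(X)$ would contradict
Theorem~\ref{thm:rompel}.
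\end{proof}

\section{$d=6$}\label{sec:six}

In this section we prove Theorem~\ref{thm:np}. Here the reduction does not
know a solution, so it is no longer enough for the distances within a grid to
reveal little. They must not depend on the solution at all.

Given $K$, let $N$ be a large enough constant multiple of $K^2$, and put
\[
B:=\bigl\{2x:\ x\in\ZZ^3,\ 1\le|x_1|\le N,\ 1\le x_2,x_3\le N\bigr\},\qquad
\mu:=24N^2 .
\]
The pairing of two patterns supported in $B$ is a polynomial in $q^4$ of
degree at most $\mu$. The absolute values of its coefficients sum to at most
$4N^6$.

\begin{definition}
An \defn{orthogonal family} is a sequence $g_1,\dots,g_K$ of non-zero,
pairwise orthogonal patterns supported in $B$. A \defn{refinement} of it is an
orthogonal family obtained by replacing one $g_l$ with a pattern of strictly
smaller support.
\end{definition}

\begin{lemma}\label{lem:family}
An orthogonal family exists. Given an oracle for the reconstruction problem in
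some dimension $d\ge3$, one can be found in expected polynomial time.
\end{lemma}

\begin{proof}
Suppose that we have $g_1,\dots,g_{j-1}$. A pattern $u$ with support equal to
$B$ is described by $N^3$ bits. The polynomials $\pr u{g_i}$, for $i<j$, can
be written with $O(KN^2\log N)$ bits, which is less than $N^3$. So they define
a circuit $h:\{0,1\}^{N^3}\to\{0,1\}^{N^3-1}$ of polynomial size. It has a
collision $u\ne u'$, and Proposition~\ref{prop:collide} finds one in an
expected constant number of trials. Put $g_j:=(u-u')/2$.
\end{proof}

\begin{proposition}\label{prop:six}
Let $d\ge6$. Let $A$ be an $m\times K$ matrix with entries in $\{0,\pm1\}$ and
between one and five non-zero entries in each row, and let
$\beta\in\{-5,\dots,5\}^m$. From $A$, $\beta$ and an orthogonal family we can
compute in polynomial time a sign system, of size polynomial in $mK$, with the
following properties.
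\begin{enumerate}
\item[(a)] Each $s\in\{\pm1\}^K$ with $As=\beta$ gives a solution of the sign
system, and different $s$ give different solutions.
\item[(b)] From any other solution we can compute a refinement of the family.
\end{enumerate}
\end{proposition}

Variable $j$ will be a copy of $\pm g_j$. A second copy of $g_j$ sees this
variable and no other, and reports it multiplied by $\pr{g_j}{g_j}$. These
multipliers differ from one variable to the next, and we use three more
dimensions to bring them to a common value.

\begin{proof}
We work in $\ZZ^3\times\ZZ^3$, with points $(x,y)$. The coordinates are
ordered so that $\sigma$ negates $x_1$ and $\tau$ negates $y_2$. For a pattern
$g$ on $\ZZ^3$, let $g[y]$ be its copy in the \emph{layer} $\ZZ^3\times\{y\}$.
Then
\begin{equation}\label{eq:layer}
\pr{g[y]}{g'[y']}=q^{|y-y'|^2}\pr g{g'} .
\end{equation}
Let $E_j:=\pr{g_j}{g_j}$. It is non-zero, since its constant term is
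$|\supp g_j|$. We use three kinds of layers.

\emph{Variable layers.} Let $y^{(j)}:=(P_j,0,0)$. The layer at $y^{(j)}$ will
hold a pattern with the same support as $g_j$.

\emph{Equation layers.} Let $J_r$ be the support of row $r$ of $A$, and put
$\Pi_r:=\prod_{j\in J_r}E_j$. Its degree is at most $5\mu$. Let
$\nu_r:=\nu+8\mu r$, where $\nu\equiv1\pmod4$ is chosen below. For each $r$ and
each $j\in J_r$, expand
\[
A_{rj}\,q^{\nu_r}\,\Pi_r/E_j=\sum_ec_e\,q^e .
\]
Every exponent $e$ here is $1$ modulo $4$. For each $e$, choose $|c_e|$ points
$y\in\ZZ^3$ with $|y-y^{(j)}|^2=e$ and $y_2>0$. In each of these layers, place
$g_j$ multiplied by the sign of $c_e$. Altogether we need at most $5m(4N^6)^4$
layers. By Theorem~\ref{thm:three}, there is a polynomially bounded $\nu$ for
which they can be chosen greedily to be distinct. We find such a $\nu$, and the
layers, by search.

\emph{Check layers.} Let $L>4P_K+\mu$ be an integer such that $L^2/4$ exceeds
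all squared distances between points of $B$ in the layers chosen so far. For
each $i$, place $g_i$ in the layer at $(P_i+iL,1,0)$ and $-g_i$ in the layer at
$(P_i-iL,1,0)$.

Let $v$ be the pattern formed by the equation and check layers. Its support
lies in $y_2>0$. Let $V$ be its Laurent polynomial, and let
$\alpha:=\alpha(1,-1)$. In our sign system, the support of $u$ consists of
$\supp v$ and the supports of the $g_j[y^{(j)}]$. Both masks are supported on
the constant term, and
\[
F:=V-V^\tau,\qquad
E:=\sum_jE_j+2\sum_r\beta_r\,q^{\nu_r}\Pi_r+\pr vv+\pr\alpha\alpha .
\]

We first consider the equation $aU+bU^\tau=F$. The polynomial $F$ is non-zero
and odd under $\tau$, so $b=-a$. After a global change of sign, $a=1$. The
variable layers lie in $y_2=0$ and so cancel from $U-U^\tau$. The equation
thus says exactly that $u=p+v$, where
\[
p=\sum_jp_j[y^{(j)}],\qquad \supp p_j=\supp g_j .
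\]
The second equation in~\eqref{eq:system} now reads
\begin{equation}\label{eq:main}
\pr pp+2\pr pv=\sum_jE_j+2\sum_r\beta_r\,q^{\nu_r}\Pi_r .
\end{equation}
By~\eqref{eq:layer}, the check layers contribute
\begin{equation}\label{eq:check}
\sum_{i\ne l}\Bigl(q^{1+(iL+P_i-P_l)^2}-q^{1+(iL-P_i+P_l)^2}\Bigr)\pr{g_i}{p_l}
\end{equation}
to $\pr pv$, since the terms with $i=l$ cancel.

Suppose that $p_j=s_jg_j$ for all $j$, with $s\in\{\pm1\}^K$. By orthogonality,
$\pr pp=\sum_jE_j$ and~\eqref{eq:check} vanishes. An equation layer that holds
$\pm g_j$ pairs only with variable $j$, and so
\[
\pr pv=\sum_r\sum_{j\in J_r}s_jE_j\cdot A_{rj}\,q^{\nu_r}\,\Pi_r/E_j
=\sum_r(As)_r\,q^{\nu_r}\Pi_r .
\]
The polynomials $q^{\nu_r}\Pi_r$ are non-zero and have no exponents in common.
Hence~\eqref{eq:main} holds if and only if $As=\beta$. This proves (a). It
also shows that every other solution has $p_l\ne\pm g_l$ for some $l$.

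Consider such a solution. By Lemma~\ref{lem:sidon} and the choice of $L$, the
integers $iL\pm(P_i-P_l)$, over all $i\ne l$ and both signs, are distinct and
exceed $L/2$. Their squares therefore differ by more than $\mu$, and they
exceed the degree of every other term in~\eqref{eq:main}. So nothing can
cancel a summand of~\eqref{eq:check}, and we get $\pr{g_i}{p_l}=0$ whenever
$i\neq l$. For an index $l$ with $p_l\ne\pm g_l$, the function $(g_l+p_l)/2$ is
a non-zero pattern with smaller support than $g_l$. It is orthogonal to every
$g_i$ with $i\ne l$. This is the refinement required in (b).
\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem~\ref{thm:np}]
By Lemma~\ref{lem:circuit}, the satisfiability of a circuit is equivalent to
the solvability of a system $As=\beta$ with $s\in\{\pm1\}^K$, as in
Proposition~\ref{prop:six}. Use the oracle and Lemma~\ref{lem:family} to find
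an orthogonal family. Build the sign system of Proposition~\ref{prop:six},
turn it into a list by Proposition~\ref{prop:signs}, and give this list to the
oracle.

If there is no realization, then the circuit is unsatisfiable, by part (a).
Otherwise we obtain either a satisfying assignment or a refinement of the
family. In the latter case, we repeat with the refined family. Each refinement
reduces $\sum_j|\supp g_j|$, so there are at most $2KN^3$ repetitions. The
entries of every query are polynomial in $mK$, and every query has at least
$m+K$ points.
\end{proof}

\section{Bonus results}

The construction also tells us how uniqueness fails outside of the generic
setting of~\cite{BK,GTT}. We say that $X$ is \defn{determined by its
distances} if every realization of $D(X)$ is congruent to $X$. A reduction is
\defn{non-uniform} if it may use a polynomially long advice string that
depends only on the length of its input.

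\begin{theorem}\label{thm:bonus}
Let $d\ge6$. Under non-uniform polynomial-time many-one reductions:
\begin{enumerate}
\item[(a)] deciding whether a list has a realization in $\RR^d$ is
NP-complete;
\item[(b)] counting its realizations, up to congruence, is \#P-hard;
\item[(c)] deciding whether a given set $X\subset\ZZ^d$ is determined by its
distances is coNP-hard.
\end{enumerate}
\end{theorem}

\begin{proof}
As advice, take, for each relevant $K$, an orthogonal family whose total
support is as small as possible. It has no refinement. By
Lemma~\ref{lem:circuit} and Propositions~\ref{prop:signs} and~\ref{prop:six},
we obtain a list whose realizations, up to congruence, are in bijection with
the satisfying inputs of a given circuit. This proves (a) and (b).

For (c), start from a circuit $h$. Form a circuit with one more input bit that
accepts the zero string and the strings $(1,\xi)$ with $h(\xi)=1$. Let $X$ be
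the realization that corresponds to the zero string. It is determined by its
distances if and only if $h$ is unsatisfiable.
\end{proof}

On the line, the number of realizations of a list is at most polynomial in
$n$~\cite{LSS}. The count behind our proofs shows how different space is.

\begin{proposition}
For infinitely many $n$, there are $2^{n-O(n^{2/3}\log n)}$ pairwise
non-congruent $n$-point subsets of $\ZZ^3$ with the same distance list.
\end{proposition}

\begin{proof}
There are $2^{N^3}$ patterns $u$ with support $B$, and $\pr uu$ takes only
$2^{O(N^2\log N)}$ values on them. Apply Lemma~\ref{lem:frame} to the most
frequent value, with $n=N^3+4$.
\end{proof}

\section{Remaining Issues}\label{sec:issues}

\subsection{Low dimensions}

We used dimensions four to six to equalize the multipliers $E_j$. Orthogonal
families already exist in $\ZZ^3$, which suggests the following.

\begin{question}
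Is the reconstruction problem NP-hard in $\RR^3$?
\end{question}

The plane seems to require a new idea. Both of our theorems begin with a set
that has far fewer distinct distances than points. By the theorem of Guth and
Katz~\cite{GK}, $n$ points in the plane have $\Omega(n/\log n)$ distinct
distances. We spend a logarithmic number of bits on the multiplicity of each
distance, so our count gives nothing there.

\begin{question}
Can the reconstruction problem in $\RR^2$ be solved in time polynomial in $n$
and the largest distance?
\end{question}

\subsection{Explicit gadgets}

Randomness in Theorem~\ref{thm:np}, and advice in Theorem~\ref{thm:bonus}, are
needed only to obtain an orthogonal family. A deterministic polynomial-time
construction of one would make the reduction in Theorem~\ref{thm:np}
deterministic. If the family also had no refinement, then realizability in
$\RR^6$ would be strongly NP-complete in the usual sense.

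\subsection{Generic points and incomplete lists}

Our hard configurations are very far from generic, as they must be when the
list is complete. For generic points and a sparse globally rigid graph, the
theorem of~\cite{GTT} guarantees uniqueness. In that setting an efficient
algorithm is known on the line, given very accurate data~\cite{CGT}. Our
methods do not say whether there is one for $d\ge2$.

\end{document}
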